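\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Dirichlet approximation and anti-canonical volumes]{Dirichlet approximation of valuations and anti-canonical volumes of klt Fano varieties}
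\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Dirichlet approximation theorem for valuations on klt Calabi--Yau pairs, with a constant that depends only on the dimension. It yields the Weak Borisov--Alexeev--Borisov Conjecture, with the optimal exponent, in a form that applies to every klt log Fano pair. If such a pair has dimension $n$ and volume greater than $C_n\epsilon^{-(2^n-n-1)}$, then it is destabilized by a geometrically integral divisor of log discrepancy less than $\epsilon$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field $k$ is any field of characteristic zero. Varieties are geometrically integral, but prime divisors need not be. Our terminology follows \cite{KM}.

\begin{definition}
Let $X$ be a normal projective variety and $B\geq 0$ a $\bQ$-divisor with $K_X+B$ $\bQ$-Cartier. We write $A_{X,B}(E)$ for the log discrepancy of a prime divisor $E$ over $X$. The pair is \emph{klt} if all these numbers are positive, and \emph{$\epsilon$-lc} if all are at least $\epsilon$. It is \emph{log Fano} if it is klt and $L=-(K_X+B)$ is ample. In that case we put
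$$
S(E)=\frac1{\Vol(L)}\int_0^\infty\Vol(L-sE)\,ds,\qquad \delta(X,B)=\inf_E\frac{A_{X,B}(E)}{S(E)},
$$
where the infimum is taken after base change to $\bar k$. We say that $E$ \emph{destabilizes} $(X,B)$ if $A_{X,B}(E)<S(E)$.
\end{definition}

The Weak BAB Conjecture predicts that $\epsilon$-lc Fano varieties of dimension $n$ have bounded volume. Jiang \cite{Ji14} proved it for $n=3$, and Birkar \cite{Bir19,Bir21} proved the full BAB Conjecture. The optimal order of the bound was found by Jiang and Zou \cite{JZ} for $n=3$. Recently Bie, Du and Yu \cite{BDY} showed that it is $\epsilon^{-(2^n-n-1)}$ for all $n$.

K-stability gives a second kind of bound. By Fujita \cite{Fuj} and Blum--Jonsson \cite{BJ}, $\Vol(L)\leq (n+1)^n\delta(X,B)^{-n}$. Thus the volume is bounded if no divisor has small log discrepancy $A$, and also if no divisor has small ratio $A/S$. Neither hypothesis implies the other.

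We show that it suffices to exclude the divisors which violate both hypotheses at once, and among those only the geometrically integral ones.

\begin{definition}
For a log Fano pair and $0<\epsilon\leq1$, let $\delta_\epsilon(X,B)$ be the minimum of $1$ and the numbers $A_{X,B}(E)/S(E)$, where $E$ runs over the geometrically integral prime divisors over $X$ with $A_{X,B}(E)<\epsilon$.
\end{definition}

Only finitely many divisors enter this definition \cite[Proposition 2.36]{KM}. We have $\delta_\epsilon=1$ for $\epsilon$-lc pairs and for K-semistable pairs.

\begin{thm}\label{main}
For each $n$ there is a constant $C_n$, independent of $k$, such that every $n$-dimensional log Fano pair $(X,B)$ and every $0<\epsilon\leq 1$ satisfy
\begin{enumerate}
\item $\Vol(-(K_X+B))\leq C_n\,\delta_\epsilon(X,B)^{-n}\,\epsilon^{-(2^n-n-1)}$;
\item $\delta(X,B)\geq C_n^{-1}\,\delta_\epsilon(X,B)\,\epsilon^{2^n-1}$.
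\end{enumerate}
\end{thm}

Both exponents of $\epsilon$ are optimal, already for $\epsilon$-lc toric pairs \cite{Am16,BDY}.

\begin{cor}\label{cor}
\leavevmode
\begin{enumerate}
\item An $n$-dimensional log Fano pair $(X,B)$ of volume greater than $C_n\epsilon^{-(2^n-n-1)}$ is destabilized by a geometrically integral divisor $E$ with $A_{X,B}(E)<\epsilon$. If $k=\bC$, then $E$ can be chosen $\Aut(X,B)$-invariant.
\item A klt Fano $n$-fold with isolated singularities, none of them $k$-rational, has volume at most $C_n$.
\item For fixed $n$, $\epsilon$ and $c>0$, the klt Fano $n$-folds with $\delta_\epsilon(X)\geq c$ and $\Vol(-K_X)\geq c$ form a bounded family over $\bar k$.
\end{enumerate}
\end{cor}

\begin{example}
Let $Y_r$ be the quotient of $\bP^1_\bC\times\bP^1_\bC$ by the diagonal action of $\mu_r$, $r\geq3$. It is K-semistable and has a divisor of log discrepancy $2/r$. Let $X=Y_r\times\bP(1,1,d)$ and $\epsilon=2/d\leq 1$. A divisor over $X$ of log discrepancy less than $\epsilon$ is toric and comes from $Y_r$, so $\delta_\epsilon(X)=1$. Yet $X$ is not $\epsilon$-lc when $r>d$, and $\delta(X)\to0$ as $d\to\infty$. Letting $r\to\infty$ shows that the lower bound on the volume in Corollary \ref{cor}(3) is needed.
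\end{example}

Behind these results is an approximation theorem in which $\epsilon$ does not appear.

\begin{definition}
A \emph{valuation} means $c\cdot\ord_E$ with $c\geq0$ real and $E$ a prime divisor over $X$. It is \emph{admissible} if $c=0$, or if $c\in\bZ$ and $E$ is geometrically integral. An \emph{anti-canonical divisor} is a $\bQ$-divisor $D\geq0$ with $K_X+D\sim_\bQ0$; its singularities may be arbitrary. We write $A_D(c\cdot\ord_E)=c\,A_{X,D}(E)$.
\end{definition}

\begin{thm}[Dirichlet's theorem for valuations]\label{dir}
For each $n$ there is a constant $C_n$ with the following property. Let $D_1,\dots,D_r$ be anti-canonical divisors on a normal projective variety $X$ of dimension $n$, with $(X,D_1)$ klt. Let $v$ be a valuation and $0<\eta\leq1$. Then there are an integer $q$ and an admissible valuation $w$ such that
$$
1\leq q\leq C_n\,\eta^{-(2^n-1)}\qquad\text{and}\qquad A_{D_i}(w)\leq q\,A_{D_i}(v)+\eta\quad\text{for all }i.
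$$
\end{thm}

The constant does not depend on $r$, on the coefficients of the $D_i$, or on the singularities of $X$. The case $X=\bP^1$ contains the approximation of a real number by fractions.

The closest earlier works are \cite{BDY} and \cite{OAI}. The first obtains the same exponents for $\epsilon$-lc pairs over $\bC$, using Jiao's projection method \cite{Jiao}. The second contains a lemma on sequences of pairs (``Comparison along long parameter intervals'') whose hypothesis concerns only divisors of small log discrepancy. Over $\bC$ one can deduce from that lemma a form of Theorem \ref{main} with unspecified dependence on $\epsilon$, and hence Corollary \ref{cor}(3). To our knowledge, Theorem \ref{dir}, the optimal exponents without the $\epsilon$-lc hypothesis, and the restriction to geometrically integral or invariant divisors are new. We use Birkar's boundedness of terminal Fano varieties and of complements, so our constants are not explicit.

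\section{Description of the proof}

Jiang's proof in dimension three rests on a reduction to Mori fiber spaces and on a lower bound for certain log canonical thresholds, which he called the generalized Ambro's conjecture. Theorem \ref{dir} gives the following form of that conjecture.

\begin{thm}\label{ambro}
For each $n$ there is a constant $c_n>0$ with the following property. Let $(X,B)$ be a projective klt pair of dimension $n$ with $-(K_X+B)$ semi-ample. Let $G\sim_\bQ-(K_X+B)$ satisfy $B+G\geq0$, and let $\epsilon,\kappa\in(0,1]$. Assume that
$$A_{X,B}(E)\geq\kappa\ord_E(G)$$
for every geometrically integral $E$ with $A_{X,B}(E)<\epsilon$. Then $(X,B+sG)$ is lc for $0\leq s\leq c_n\kappa\,\epsilon^{2^n-1}$.
\end{thm}

The proof carries the exponent of $\eta$ over to $\epsilon$. By the sharpness statement in \cite[Theorem 1.3]{BDY}, the exponent in Theorem \ref{dir} is therefore optimal.

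We prove Theorem \ref{dir} by induction on the dimension. As in \cite{Ji14}, we may assume that $X\to Z$ is a Mori fiber space. Its generic fiber $F$ is a terminal Fano variety, of dimension $d$ say. We first approximate $v|_Z$ by an admissible valuation $u$, and then lift a multiple of $u$ to $X$ in three steps.
\begin{itemize}
\item[(1)] For each convex combination of the $D_i$, the induction gives a valuation over $u$ satisfying the corresponding inequality. The summation formula for multiplier ideals produces a single valuation satisfying all the inequalities.
\item[(2)] This valuation can be chosen to be a geometrically integral lc place of a bounded complement.
\item[(3)] It then lies in a polyhedron of valuations of dimension at most $d$, on which all the $A_{D_i}$ are uniformly Lipschitz. There the classical theorem of Dirichlet applies.
\end{itemize}
Step (3) needs a multiplier of size $\eta^{-d}$, so the error on the base must be of size $\eta^{d+1}$. This recursion produces the exponent $2^n-1$. A second induction, using the same lifting step, gives the volume exponent.

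The use of complements and bounded toroidal models comes from Birkar \cite{Bir21,Bir23}, and steps (2) and (3) are close to the first section of \cite{OAI}. Induction over Mori fiber spaces through the canonical bundle formula, and characteristic polynomials of finite maps, are also used in \cite{BDY}. The argument for geometric integrality in (2) is Koll\'ar's \cite{Kol}.

Section \ref{s:pre} collects the results we quote, and Section \ref{s:mfs} carries out the reduction to Mori fiber spaces. Section \ref{s:fib} contains the lifting step. Theorems \ref{dir}, \ref{ambro} and \ref{main}(2) are proved in Section \ref{s:amb}, and Theorem \ref{main}(1) and Corollary \ref{cor} in Section \ref{s:vol}.

\section{Preliminaries}\label{s:pre}

The letter $C$ denotes a constant depending only on the dimension; it may change from line to line. \emph{Bounded} means bounded by such a constant.

\subsection{Valuations and forms}
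The restriction of a valuation to a subfield of $k(X)$ containing $k$ is again a valuation in our sense. A prime divisor $E$ is geometrically integral exactly when $k$ is algebraically closed in $k(E)$. Hence restriction preserves admissibility.

A \emph{form of weight $m$} is a nonzero rational section $\phi$ of $mK_X$. Its \emph{boundary} on a normal model is $-\Div(\phi)/m$. These boundaries define crepant sub-pairs, with log discrepancy function
$$A_\phi(c\cdot\ord_E)=c\,(1+\ord_E(\phi)/m).$$
Every anti-canonical divisor is the boundary of a form. For a function $h$ we have $A_{h\phi}(w)=A_\phi(w)+w(h)/m$. By the Hurwitz formula, $A_\phi(w)$ is unchanged when $\phi$ and $w$ are extended to a finite extension of $k(X)$.

Let $w$ be a valuation on $X\times\bP^1$ and $D'=D\times\bP^1+X\times\{0,\infty\}$. Then
\begin{equation}\label{prod}
A_{D'}(w)\geq A_D(w|_X).
\end{equation}
Indeed, if $w|_X=c\cdot\ord_E$, then on a model $Y$ containing $E$ the divisor $E\times\bP^1+Y\times\{0,\infty\}$ has simple normal crossings at the center of $w$.

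For a log Fano pair, let $T(E)$ be the supremum of $\ord_E(G)$ over effective $G\sim_\bQ L$. By \cite{BJ},
\begin{equation}\label{ST}
T(E)/(n+1)\leq S(E)\leq T(E).
\end{equation}

\subsection{Boundedness}
We use the results of \cite{BCHM}, which hold over $k$ (see \cite{LM}), and two theorems of Birkar.

\begin{thm}[{\cite[Theorem 1.1]{Bir21}}]\label{bab}
There is a bounded $\ell$ such that, for every terminal Fano variety $F$ of dimension $d$ over a field of characteristic zero, $H=-\ell K_F$ is very ample and $H^d$ is bounded.
\end{thm}

\begin{thm}[{\cite[Theorem 1.8]{Bir19}}]\label{comp}
There is a bounded $N$ with the following property. Let $Y\to U$ be a contraction of Fano type, and $(Y,E)$ an lc pair with $E$ reduced and $-(K_Y+E)$ nef over $U$. Let $P\subset U$ be a geometrically integral prime divisor. Then over a neighborhood of the generic point of $P$ there is $\Lambda\geq E$ with $(Y,\Lambda)$ lc and $N(K_Y+\Lambda)\sim0$.
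\end{thm}

Both are stated over algebraically closed fields. The first descends at once. In the second, a general member of the relative linear system $|-N(K_Y+E)|$ also gives a complement, and such a member exists over the infinite field $k$.

\subsection{Multiplier ideals and toroidal morphisms}
\begin{thm}[{\cite{Tak}, \cite{JM}}]\label{sum}
Let $g_1,\dots,g_r$ be nonzero regular functions on a normal $\bQ$-Gorenstein variety, and let $\gamma>0$. Then
$$
\cJ\big((g_1,\dots,g_r)^\gamma\big)=\sum_{\lambda_i\geq0,\ \sum\lambda_i=1}\cJ\big(g_1^{\gamma\lambda_1}\cdots g_r^{\gamma\lambda_r}\big).
$$
\end{thm}
This holds over $k$ because multiplier ideals commute with field extensions.

\begin{thm}[{\cite[Theorem 1.1]{ADK}}]\label{tor}
A surjective morphism of integral projective schemes over a field of characteristic zero becomes, after projective birational modifications of source and target, a toroidal morphism between smooth schemes with simple normal crossing boundaries. The complement of the boundary of the source can be required to embed in a given dense open subset of the original source.
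\end{thm}

\section{Reduction to Mori fiber spaces}\label{s:mfs}

The total space of a Mori fiber space is understood to be $\bQ$-factorial and terminal. The first lemma is the construction of \cite[Section 4]{Ji14}.

\begin{lem}\label{mfs}
Suppose that $X$ has a klt anti-canonical divisor. Then one of the following holds:
\begin{enumerate}
\item $A_D\geq0$ for every anti-canonical divisor $D$ on $X$;
\item $X$ is birational to a Mori fiber space $X'\to Z$, and every anti-canonical divisor on $X$ is crepant to an anti-canonical divisor on $X'$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a small $\bQ$-factorialization $X_0$ and a terminalization $\pi:X_1\to X_0$. Since $\pi^*K_{X_0}-K_{X_1}\geq0$, the crepant pullback of any $D$ to $X_1$ is effective. If $K_{X_1}$ is pseudo-effective, this pullback is zero and (1) holds. Otherwise a $K_{X_1}$-MMP ends with a Mori fiber space. It extracts no divisor, so the boundary of the form defining $D$ stays effective.
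\end{proof}

Let $f:X\to Z$ be a contraction of normal projective varieties and $D$ an anti-canonical divisor on $X$. We call $D$ \emph{generically klt} if $(X,D)$ is klt over the generic point of $Z$. For a valuation $u$ on $Z$ put
$$\psi_D(u)=\inf\{A_D(w)\mid w|_Z=u\}.$$
This is concave in $D$. If $D$ is generically klt, then $\psi_D(0)=0$.

\begin{lem}\label{cbf}
Let $B$ and $D$ be anti-canonical divisors on $X$, with $B$ klt and $D$ generically klt. For every $\theta>0$ there is an anti-canonical divisor $\Delta$ on $Z$ such that
$$\psi_D-\theta\psi_B\leq A_\Delta\leq\psi_D.$$
In particular, $(Z,\Delta)$ is klt if $D=B$ and $\theta<1$.
\end{lem}
\begin{proof}
We may assume $\dim Z>0$. Since we can average over Galois conjugates, we may also assume $k=\bar k$. By the canonical bundle formula (\cite[Theorem 2.7]{Am04}, \cite[Theorem 3.3]{Am05}), there are a smooth projective model $Z'\to Z$ and $\bQ$-divisors $D'$, $M$ on $Z'$ with
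$$K_{Z'}+D'+M\sim_\bQ0,\qquad \psi_D=A_{Z',D'},$$
where $M$ is the pullback of a nef and big divisor by a surjective morphism. The image of $D'$ on $Z$ is effective because $D\geq0$. We may assume that also $\psi_B=A_{Z',B'}$ for a sub-klt pair $(Z',B')$. Then $A_{Z',0}\leq c\,\psi_B$ for some $c>0$.

There is a fixed $M_0\geq0$ such that $M-M_0/j$ is semi-ample for all $j\geq1$. Write $M-M_0/j\sim_\bQ G/j'$ with $j'\geq j$ and $G$ smooth or zero, and put $M_j=M_0/j+G/j'$. Then $0\leq u(M_j)\leq (c'/j)A_{Z',0}(u)$ for all $u$, with $c'$ independent of $j$. For large $j$, the image $\Delta$ of $D'+M_j$ on $Z$ has the required property.
\end{proof}

\section{Approximation along the fibers}\label{s:fib}

In this section $f:X\to Z$ is a contraction of normal projective varieties whose generic fiber $F$ is a terminal Fano variety of dimension $d\geq1$. For $\lambda$ in the standard simplex we write $D_\lambda=\sum\lambda_iD_i$. Our goal is the following.

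\begin{prop}\label{lift}
Let $D_1,\dots,D_r$ be anti-canonical divisors on $X$, with $D_1$ generically klt. Let $u$ be an admissible valuation on $Z$, and let $c_1,\dots,c_r$ be real numbers. Assume that
$$\psi_{D_\lambda}(u)\leq\sum\lambda_ic_i$$
for every rational $\lambda$ such that $D_\lambda$ is generically klt. Then for every $0<\eta\leq1$ there are an integer $1\leq q\leq C\eta^{-d}$ and an admissible valuation $w$ on $X$ with
$$A_{D_i}(w)\leq qc_i+\eta\quad\text{for all }i.$$
\end{prop}

Fix a geometrically integral prime divisor $P$ over $Z$, and a smooth affine model $U$ of $k(Z)$ on which $P=\Div(t)$. We shrink $U$ around the generic point of $P$ whenever convenient. Let $\cV$ be the set of valuations of $k(X)$ that are nonnegative on $\OO_{U,P}$. Those with $w(t)=0$ are \emph{horizontal}.

Call a form \emph{effective} if its boundary on $F$ is effective. Call it \emph{generically klt} if its log discrepancy is positive on nontrivial horizontal valuations. For a generically klt form put
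$$\beta(\phi)=\min\{A_\phi(w)/w(t)\mid w\in\cV,\ w(t)>0\}.$$
The minimum is attained on a log resolution. We say that $E$ \emph{computes} $\phi$ if $\ord_E$ attains it.

\subsection{Models over $U$}

\begin{lem}\label{model}
Let $\phi$ be effective and generically klt. There is a $\bQ$-factorial klt pair $(X',\Gamma)$, projective over $U$, such that
\begin{itemize}
\item $\Gamma$ is big over $U$ and $K_{X'}+\Gamma\sim_\bQ0$;
\item the generic fiber is isomorphic to $F$ in codimension one;
\item $A_{X',\Gamma}(w)=A_\phi(w)-\beta_0w(t)$ on $\cV$, for some $\beta_0\in\bQ$.
\end{itemize}
There is also a klt variety $X''$, projective over $U$, with generic fiber $F$ and with $-K_{X''}$ ample.
\end{lem}
\begin{proof}
Let $\Delta$ be the boundary of $\phi$ on $F$. Take a log resolution $W$ of a projective model of $(F,\Delta)$ over $U$. Let $\Gamma_W$ be the strict transform of $\Delta$ plus $1-\sigma$ times the sum of the horizontal exceptional divisors, with $\sigma>0$ small. Then $(W,\Gamma_W)$ is klt, and $\Gamma_W$ is big over $U$ because $\Delta$ is ample.

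Let $(X',\Gamma)$ be a good minimal model of $(W,\Gamma_W)$ over $U$. On the generic fiber, $K_W+\Gamma_W$ is $\bQ$-linearly equivalent to an effective divisor whose components are exactly the exceptional divisors over $F$. So these are the horizontal divisors that get contracted. The ample model of $K_{X'}+\Gamma$ is birational to $U$, so $K_{X'}+\Gamma\sim_\bQ0$ after shrinking $U$. The difference between $\Gamma$ and the boundary of $\phi$ is vertical and $\bQ$-principal, so after shrinking it is a multiple of $\Div(t)$.

Finally $X'$ is of Fano type over $U$, and we let $X''$ be its relative anti-canonical model.
\end{proof}

\subsection{A minimax lemma}

For forms $\phi_1,\dots,\phi_r$ put $A_\lambda=\sum\lambda_iA_{\phi_i}$. If $\lambda$ is rational, this is the log discrepancy function of a form $\phi_\lambda$.

\begin{lem}\label{minimax}
Let $\phi_1,\dots,\phi_r$ be effective forms, with $\phi_1$ generically klt. Assume that $\beta(\phi_\lambda)\leq0$ whenever $\phi_\lambda$ is generically klt. Then there is an effective, generically klt form $\phi$ such that every $E$ computing $\phi$ satisfies $A_{\phi_i}(E)\leq0$ for all $i$.
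\end{lem}
\begin{proof}
After taking powers, the $\phi_i$ have a common, sufficiently divisible weight $m\geq2$. Put $s_i=\phi_i^{-1}$. Choose a smooth model $W$, projective over $U$, on which
$$\Div(s_i)=\Phi+M_i,$$
where the $M_i\geq0$ span a free linear system and $\operatorname{Supp}\Phi\cup\operatorname{Supp}\Div(t)$ has simple normal crossings. Then $A^*:=\max_iA_{\phi_i}$ is the log discrepancy function of $(W,\Phi/m)$. It is positive on nontrivial horizontal valuations. Let $b$ be the minimum of $A^*(E)/\ord_E(t)$ over the components $E$ of $\Div(t)$. After shrinking $U$,
\begin{equation}\label{Astar}
A^*(w)\geq b\,w(t)\quad\text{for all $w$ with a center on $W$.}
\end{equation}

We claim that $b\leq0$. Suppose that $b>0$. Let $X''$ be as in Lemma \ref{model}. We may assume that $mb\in\bZ$ and that $mK_{X''}$ is Cartier. Choose an integer $\nu\geq0$ such that the sections $g_i=t^{m(b+\nu)}s_i$ of $-mK_{X''}$ are regular. They are functions on the cone
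$$\widehat X=\Spec\bigoplus_{j\geq0}H^0(X'',-jmK_{X''}).$$
The total space $\mathbb L$ of the line bundle $mK_{X''}$ maps to $\widehat X$, contracting the zero section $E_0$. Since $K_{\mathbb L}+(1-\frac1m)E_0\sim_\bQ0$, the cone is $\bQ$-Gorenstein and this divisor is the pullback of $K_{\widehat X}$.

Let $0<\sigma<1$ and $\gamma=(1-\sigma)/m$. Each $g_i$ vanishes to order one along $E_0$, and $1-\frac1m+\gamma<1$. Hence whether a function on $U$ lies in one of the multiplier ideals of Theorem \ref{sum} can be checked on $X''$. Explicitly, $t^\nu\in\cJ((g_1,\dots,g_r)^\gamma)$ if and only if
\begin{equation}\label{member}
\sigma\big(A_{X'',0}(w)+\nu w(t)\big)+(1-\sigma)\big(A^*(w)-b\,w(t)\big)>0
\end{equation}
for every nontrivial $w$ with a center on $X''$. The criterion for $\cJ(\prod g_i^{\gamma\lambda_i})$ is the same with $A_\lambda$ in place of $A^*$.

Inequality \eqref{member} holds by \eqref{Astar}, so $t^\nu\in\sum_\lambda\cJ(\prod g_i^{\gamma\lambda_i})$. These ideals are graded. Their degree zero parts localize to ideals of the discrete valuation ring $\OO_{U,P}$, which are totally ordered. So one of the localizations contains $t^\nu$. For the corresponding $\lambda$, inequality \eqref{member} holds with $A_\lambda$ in place of $A^*$ for all nontrivial $w\in\cV$.

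Let $\sigma\to0$ and take a limit point of these $\lambda$. We obtain $\lambda$ with $A_\lambda(w)\geq b\,w(t)$ on $\cV$. Moving $\lambda$ slightly towards $(1,0,\dots,0)$ makes $A_\lambda$ positive on all nontrivial $w\in\cV$. This amounts to finitely many strict inequalities on a log resolution, so it also holds for some rational $\lambda$. Then $\phi_\lambda$ is generically klt and $\beta(\phi_\lambda)>0$, a contradiction. The claim follows.

Now let $s$ be a general $k$-linear combination of the $s_i$, and put $\phi=s^{-1}$. This form is effective. Its boundary on $W$ is $(\Phi+M)/m$, with $M$ a general member of a free system. By Bertini's theorem, $\phi$ is generically klt and $\beta(\phi)=b$. Moreover every $E$ computing $\phi$ has $\ord_E(M)=0$. Thus $A^*(E)=b\ord_E(t)\leq0$.
\end{proof}

\subsection{A bounded complement}

\begin{lem}\label{place}
Let $\phi$ be effective and generically klt. There are a geometrically integral divisor $E$ computing $\phi$ and an effective form $\omega$ of bounded weight $N$ such that $A_\omega\geq0$ on $\cV$ and $A_\omega(E)=0$.
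\end{lem}
\begin{proof}
Let $(X',\Gamma)$ be as in Lemma \ref{model}, and let $\beta>0$ be the log canonical threshold of $\Div(t)$. The divisors computing $\phi$ are the lc places of $(X',\Gamma+\beta\Div(t))$.

Write $\Gamma\sim_\bQ H_0+G_0$ with $H_0$ ample and $G_0\geq0$. Take a log resolution $\pi:W\to X'$ of $\Gamma+G_0+\Div(t)$, with an exceptional $\bQ$-divisor $\Xi\geq0$ such that $\pi^*H_0-\Xi$ is ample. For small $\sigma>0$ define $\Theta$ by
$$K_W+\Theta=\pi^*\big(K_{X'}+(1-\sigma)\Gamma+\sigma G_0\big)+\sigma\Xi+\Xi'+\beta'\Div(t).$$
Here $\Xi'\geq0$ is a general $\bQ$-divisor supported on $\Div(t)$, with coefficients much smaller than $\sigma$. The number $\beta'>0$ is chosen so that the largest coefficient of $\Theta$ is one. That coefficient belongs to a single component $E$, and $E$ computes $\phi$ because $\sigma$ is small.

The divisor $-(K_W+\Theta)$ is ample, and $R=\lceil E-\Theta\rceil$ is effective and $\pi$-exceptional. Let $g:W\to U$ be the structure map. By Kawamata--Viehweg vanishing,
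$$\OO_U=g_*\OO_W(R)\longrightarrow g_*\OO_E(R)\supset g_*\OO_E$$
is surjective. Hence $g_*\OO_E=\OO_P$. Since $E$ is smooth, $k(P)$ is algebraically closed in $k(E)$. So $E$ is geometrically integral.

Let $Y\to X'$ be a $\bQ$-factorial model extracting only $E$, with $Y=X'$ if $E$ lies on $X'$. It exists and is of Fano type over $U$, because $E$ has log discrepancy less than one for the klt pair $(X',\Gamma+\beta''\Div(t))$ when $\beta''$ is slightly less than $\beta$. The crepant pullback of $\Gamma+\beta\Div(t)$ is an lc Calabi--Yau boundary on $Y$ containing $E$.

A $-(K_Y+E)$-MMP over $U$ therefore ends with an lc pair $(Y',E')$ such that $-(K_{Y'}+E')$ is nef and $A_{Y',E'}\leq A_{Y,E}$. It does not contract $E$, since $Y'$ is klt and $A_{Y,E}(E)=0$. Theorem \ref{comp} gives a form $\omega$ of weight $N$ with
$$0\leq A_\omega\leq A_{Y',E'}\leq A_{Y,E}\quad\text{on }\cV.$$
Thus $A_\omega(E)=0$. The form is effective because every prime divisor of $F$ appears on $Y$.
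\end{proof}

\subsection{Approximation near an lc place}

\begin{lem}\label{near}
Let $\omega$ and $E$ be as in Lemma \ref{place}. Let $u=e\cdot\ord_P$ with $e$ a positive integer, and let $v$ be the multiple of $\ord_E$ that restricts to $u$. For every $0<\eta\leq1$ there are an integer $1\leq q\leq C\eta^{-d}$ and an admissible valuation $w$ with $w|_Z=qu$ such that
$$|A_\chi(w)-qA_\chi(v)|\leq\eta\quad\text{for every effective form }\chi.$$
\end{lem}
\begin{proof}
\emph{Step 1. A toroidal model with bounded charts.}
Embed $F$ by $H=-\ell K_F$ in a projective space $\bP$ of bounded dimension. Since $N$ is bounded, the support of the boundary of $\omega$ on $F$ has bounded degree. So some hypersurface of bounded degree contains this support and the singular locus of $F$, but does not contain $F$. Let $F^\circ$ be its complement in $F$.

By the theory of Hilbert schemes, there are a scheme $T$ of finite type over $\bQ$ and a locally closed subscheme $\mathcal F\subset\bP\times T$, depending only on the dimension, such that $F^\circ$ is the pullback of $\mathcal F$ by a point $\Spec k(Z)\to T$. Apply Theorem \ref{tor} and noetherian induction, discarding the points of $T$ whose fibers are not geometrically integral of dimension $d$. This divides $T$ into finitely many strata $T^\circ$, each with a toroidal morphism of smooth projective simple normal crossing pairs
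$$(\cY,\Sigma_\cY)\to(\overline T,\Sigma_T).$$
Here $T^\circ$ is open in $\overline T\setminus\Sigma_T$. Over $T^\circ$, the scheme $\cY\setminus\Sigma_\cY$ is open in $\mathcal F$ and dense in each fiber.

The morphism is log smooth. So we can cover $\cY$ by finitely many affine charts carrying the following data:
\begin{itemize}
\item equations $z_l$ for the components of $\Sigma_\cY$, and local equations $t_j$ for those of $\Sigma_T$, with $t_j=(\text{unit})\cdot\prod_lz_l^{a_{jl}}$;
\item functions $x_1,\dots,x_d$, each a unit or one of the $z_l$, such that the $\dlog x_i$ form a basis of the relative logarithmic differentials.
\end{itemize}
The integers $a_{jl}$ are bounded. By shrinking the strata during the induction, we arrange that on every fiber each $x_i$ is a quotient of two nonzero homogeneous polynomials of bounded degree $b$.

The point $\Spec k(Z)\to T^\circ$ extends to a morphism $U\to\overline T$ for which the preimage of $\Sigma_T$ lies in $P$. Let $V$ be the fine and saturated base change of $(\cY,\Sigma_\cY)$ to $(U,P)$. It is proper and log smooth over $(U,P)$, hence log regular \cite{Kato}. Thus $V$ is a normal model of $k(X)$ with a toroidal boundary $\Sigma$, which contains the support of $\Div(t)$. Let $\xi$ generate $\OO_U(K_U+P)$. Over each chart, $\OO_V(K_V+\Sigma)$ is generated by
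$$\vartheta=\dlog x_1\wedge\dots\wedge\dlog x_d\wedge\xi.$$

After shrinking $U$, the boundary of $\omega$ on $V$ is supported on $\Sigma$ and has coefficients at most one. Hence $0\leq A_{V,\Sigma}(v)\leq A_\omega(v)=0$. So $v$ is a toroidal valuation, and its center $p$ is the generic point of a stratum.

\emph{Step 2. A polyhedron of valuations.}
Fix a chart containing the image of $p$, and let $z_1,\dots,z_s$ be the equations that vanish at this image. The characteristic monoid of $V$ at $p$ is the saturated pushout of those of $\cY$ and $U$, modulo units. Therefore the rational points of the cone at $p$ that lie over $u$ form the polyhedron
$$\Pi=\Big\{y\in\bQ_{\geq0}^s\ \Big|\ \sum_la_{jl}y_l=u(t_j)\text{ for all }j\Big\}.$$
The residues of the relative logarithmic differentials span the quotient of the $s$-dimensional space by the rows of $(a_{jl})$. So the kernel of this matrix has dimension at most $d$.

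Each $y\in\Pi$ gives a toroidal valuation $v_y$ with $v_y(z_l)=y_l$ and $v_y|_Z=u$ (see \cite{Kato} and \cite[Section 3]{BM}). We have $v=v_{y^0}$ for some $y^0\in\Pi$. For a fixed function $h$, the value $v_y(h)$ is continuous and piecewise affine in $y$.

The center of $v_y$ is the generic point of a stratum whose closure is normal at $p$, and the residue field of $v_y$ is purely transcendental over the function field of that stratum. By normality, an element of this function field that is algebraic over $k$ is regular at $p$. It therefore embeds in $k(p)\subset k(E)$, and so lies in $k$. Consequently
\begin{equation}\label{adm}
q\,v_y\text{ is admissible whenever $q$ is a positive integer and }qy\in\bZ^s.
\end{equation}

\emph{Step 3. A Lipschitz bound.}
We show that every effective form $\chi$ satisfies
\begin{equation}\label{lip}
|A_\chi(v_y)-A_\chi(v_{y'})|\leq C|y-y'|\qquad(y,y'\in\Pi).
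\end{equation}
Let $m$ be the weight of $\chi$ and put $h=\chi/\vartheta^m$. Since $A_\vartheta(v_y)=0$, we have $A_\chi(v_y)=v_y(h)/m$. On $F$, the form $\chi$ has no zeros, and $\vartheta$ has at most simple poles along the zeros and poles of the $x_i$. So the divisor of zeros of $h$ on $F$ has degree at most $Cm$.

The restriction of $v_y$ to $k(Z)(x_1,\dots,x_d)$ also has $A_\vartheta=0$. On $U\times(\bP^1)^d$, the boundary of $\vartheta$ is the sum of the pullback of $P$ and the toric boundary. So this restriction is the Gauss valuation
\begin{equation}\label{gauss}
\sum c_\alpha x^\alpha\longmapsto\min_\alpha\Big(u(c_\alpha)+\sum_i\alpha_iv_y(x_i)\Big).
\end{equation}
Each $v_y(x_i)$ is zero or a coordinate of $y$.

Resolve the map $(x_1,\dots,x_d,h):F\dashrightarrow(\bP^1)^{d+1}$, and let $N_1,\dots,N_d,N_h$ be the pullbacks of the hyperplane classes. The image cycle has an equation $\sum_jb_j(x)\zeta^j$, which is proportional to the characteristic polynomial of $h$ over $k(Z)(x)$. The classes $N_1,\dots,N_d,N_h,H$ are nef and each $bH-N_i$ is effective. Hence the degree of this equation in $x_i$ is
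$$N_h\cdot\prod_{i'\neq i}N_{i'}\leq b^{d-1}N_h\cdot H^{d-1}\leq Cm.$$
By \eqref{gauss}, $v_y(b_j)$ is a $Cm$-Lipschitz function of $y$ for each nonzero $b_j$. The ordered slopes of the Newton polygon are then $Cm$-Lipschitz as well. For every $y$, the number $-v_y(h)$ is one of these finitely many slopes. Being continuous and piecewise affine, it is itself $Cm$-Lipschitz. This proves \eqref{lip}.

\emph{Step 4. Dirichlet's theorem.}
Solve the equations of $\Pi$ in terms of at most $d$ of the coordinates. The other coordinates are affine functions of these. Their linear coefficients are bounded, and all their coefficients have a bounded common denominator, because $u(t_j)\in\bZ$.

Let $J$ be a positive integer. Apply Dirichlet's theorem with precision $1/J$ to the free coordinates of $y^0$, and clear that denominator. We obtain $1\leq q\leq CJ^d$ and $y'\in\bZ^s$ with
$$\sum_la_{jl}y'_l=q\,u(t_j),\qquad|y'-qy^0|\leq C/J.$$
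Take $J=\lceil C'/\eta\rceil$ for a large bounded $C'$. Then $y'_l>-1$, so $y'_l\geq0$ and $y'/q\in\Pi$. By \eqref{adm} and \eqref{lip}, the valuation $w=q\,v_{y'/q}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
First let $u=e\cdot\ord_P$ with $e>0$. Let $Q$ be the bound on $q$ in Lemma \ref{near} for the error $\eta/2$. Increase each $c_i$ by at most $\eta/(2Q)$ to a rational number $c_i'$. Take a form of sufficiently divisible weight $m$ with boundary $D_i$, and multiply it by $t^{-mc_i'/e}$. The resulting effective form $\phi_i$ satisfies
$$A_{\phi_i}(w)=A_{D_i}(w)-c_i'\,w(t)/e.$$
The hypothesis gives $\beta(\phi_\lambda)\leq0$ for generically klt $\phi_\lambda$. Apply Lemmas \ref{minimax}, \ref{place} and \ref{near} in turn. We get $v$ with $A_{\phi_i}(v)\leq0$, and then $q\leq Q$ and an admissible $w$ with $w(t)=qe$ and $A_{\phi_i}(w)\leq\eta/2$. Hence $A_{D_i}(w)\leq qc_i+\eta$.

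If $u=0$, the hypothesis says that $\sum\lambda_ic_i\geq0$ for generically klt $D_\lambda$. Apply the first case to $X\times\bP^1\to Z\times\bP^1$, the divisors $D_i\times\bP^1+X\times\{0,\infty\}$, and the valuation $\ord_{Z\times\{0\}}$. Its hypothesis holds because $X\times\{0\}$ has log discrepancy zero. Now restrict $w$ to $X$ and use \eqref{prod}.
\end{proof}

\section{Dirichlet's theorem and the generalized Ambro's conjecture}\label{s:amb}

\begin{proof}[Proof of Theorem \ref{dir}]
We use induction on $n$. If $n=0$, or in case (1) of Lemma \ref{mfs}, take $q=1$ and $w=0$. So we may assume that $X\to Z$ is a Mori fiber space of relative dimension $d$.

Let $Q_2$ be the bound in Proposition \ref{lift} for the error $\eta/2$. Put $\eta_1=\eta/(4Q_2)$, and let $Q_1$ be the bound of the theorem in dimension $n-d$ for the error $\eta_1$. Put $R=\max_i|A_{D_i}(v)|$, and abbreviate $A_\lambda=A_{D_\lambda}$ and $\psi_\lambda=\psi_{D_\lambda}$. Fix $0<\theta\leq1/2$ so small that
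\begin{equation}\label{theta}
\eta_1+\theta(3Q_1R+2)\leq2(1-\theta)\eta_1.
\end{equation}

We first reduce to finitely many $\lambda$. Let $\Omega$ be the set of $\lambda$ for which $D_\lambda$ is generically klt. Let $\Omega_0$ be the set of interior points of the simplex for which $D_\lambda$ is klt; it is nonempty and open. For each $\lambda\in\overline\Omega$, the open set $(1-\theta)\lambda+\theta\Omega_0\subset\Omega$ contains a rational point $\mu$, and the same $\mu$ serves for all nearby $\lambda$. By compactness, finitely many $\mu$ serve for all $\lambda\in\overline\Omega$. If $\mu$ serves for $\lambda$, then
\begin{equation}\label{net}
(1-\theta)\psi_\lambda\leq\psi_\mu,\qquad A_\mu(v)\leq(1-\theta)A_\lambda(v)+\theta R.
\end{equation}

Apply Lemma \ref{cbf}, with $B=D_1$ and this $\theta$, to $D_1$ and to each $D_\mu$. We obtain a klt anti-canonical divisor $\Delta_1$ and anti-canonical divisors $\Delta_\mu$ on $Z$. The induction hypothesis, applied to these and to $v|_Z$, gives $q_1\leq Q_1$ and an admissible $u$. Since $A_{\Delta_\mu}(v|_Z)\leq\psi_\mu(v|_Z)\leq A_\mu(v)$, and likewise for $\Delta_1$, we have
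$$\psi_{D_1}(u)\leq2A_{\Delta_1}(u)\leq2(Q_1R+1)$$
and
$$\psi_\mu(u)\leq A_{\Delta_\mu}(u)+\theta\psi_{D_1}(u)\leq q_1A_\mu(v)+\eta_1+2\theta(Q_1R+1).$$
Together with \eqref{net} and \eqref{theta}, this gives
$$\psi_\lambda(u)\leq q_1A_\lambda(v)+2\eta_1\quad\text{for all }\lambda\in\Omega.$$

So Proposition \ref{lift} applies with $c_i=q_1A_{D_i}(v)+2\eta_1$. It gives $q_2\leq Q_2$ and an admissible $w$ with
$$A_{D_i}(w)\leq q_1q_2A_{D_i}(v)+2Q_2\eta_1+\eta/2=q_1q_2A_{D_i}(v)+\eta.$$
Finally $q_1q_2\leq C\eta^{-p}$, where
$$p=d+(d+1)(2^{n-d}-1)=(d+1)2^{n-d}-1\leq2^n-1.\qedhere$$
\end{proof}

For the rest of the paper, given a klt pair $(X,B)$ with $L=-(K_X+B)$ semi-ample, we write $A=A_{X,B}$. We choose an effective $M\sim_\bQ L$ with $(X,B+2M)$ klt. Then $B+M$ is a klt anti-canonical divisor and
\begin{equation}\label{half}
A/2\leq A_{B+M}\leq A.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ambro}]
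Put $\eta=\epsilon/5$, and let $Q$ be the corresponding bound in Theorem \ref{dir}. Let $v$ be a nontrivial valuation, scaled so that $A(v)=\eta/Q$. Apply Theorem \ref{dir} to $B+M$ and $B+G$. We get $1\leq q\leq Q$ and an admissible $w$ with
$$A(w)\leq2A_{B+M}(w)\leq4\eta<\epsilon,\qquad A(w)-w(G)\leq2\eta-q\,v(G).$$
By the first inequality the hypothesis applies to $w$, so $w(G)\leq4\eta/\kappa$. By the second, $v(G)\leq6\eta/\kappa=(6Q/\kappa)A(v)$. Thus $(X,B+sG)$ is lc for $0\leq s\leq\kappa/(6Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
By \eqref{ST}, Theorem \ref{ambro} applies to every effective $G\sim_\bQ L$ with $\kappa=\delta_\epsilon/(n+1)$. Hence every prime divisor $E$ over $X$ satisfies
$$A(E)\geq c_n\kappa\,\epsilon^{2^n-1}T(E)\geq c_n\kappa\,\epsilon^{2^n-1}S(E).$$
If $\delta(X,B)\geq1$ there is nothing to prove. Otherwise $\delta(X,B)$ is the infimum of $A(E)/S(E)$ over geometrically integral divisors defined over $k$, by \cite[Theorem 1.2]{Zh}.
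\end{proof}

\section{Weak BAB Conjecture for klt log Fano pairs}\label{s:vol}

We bound the volume by finding a monomial valuation along which no anti-canonical divisor vanishes too much. To have enough rational points we work over a \emph{pseudo algebraically closed} field, that is, a field over which every variety has a dense set of rational points. Put $a_n=2^n-n-1$.

\begin{prop}\label{mono}
For each $n$ there is a constant $R_n\geq1$ with the following property. Let $k$ be pseudo algebraically closed. Let $B$ be a klt anti-canonical divisor on a normal projective $n$-fold $X$, let $X^\circ\subset X$ be dense and open, and let $0<\eta\leq1$. Then there is a valuation $v$, monomial at a smooth $k$-point of $X^\circ$, such that:
\begin{enumerate}
\item its $n$ weights are rational numbers in $(0,1]$ with product at least $\eta^{a_n}/R_n$;
\item if $D$ is an anti-canonical divisor with $A_D\leq2A_B$ and $A_D(v)\leq-R_n$, then some admissible $w$ satisfies $A_B(w)\leq\eta$ and $A_D(w)\leq-\eta$.
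\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $n$. If $n=0$, or in case (1) of Lemma \ref{mfs}, no such $D$ exists, and we take all weights equal to one. So let $f:X\to Z$ be a Mori fiber space of relative dimension $d$. Let $Q\leq C\eta^{-d}$ be an integer bound in Proposition \ref{lift} for the error $\eta/2$, and put
$$\eta_1=\frac\eta{10Q},\qquad\tau=\frac1{40Q}.$$
By Lemma \ref{cbf}, $Z$ has an anti-canonical divisor $\Delta_0$ with $\frac9{10}\psi_B\leq A_{\Delta_0}\leq\psi_B$.

\emph{Construction of $v$.} Apply the induction hypothesis to $(Z,\Delta_0)$ and $\eta_1$. It gives a valuation $u_0$, monomial in coordinates $z_1,\dots,z_{n-d}$ at a general $k$-point $z$. In particular $f$ is flat over $z$ and $X_z$ is a terminal Fano variety. Choose a $k$-point $x\in X^\circ\cap X_z$ at which $f$ is smooth, and complete the coordinates by $y_1,\dots,y_d$. Let $v$ be the monomial valuation with weights $\tau u_0(z_i)$ on the $z_i$ and $1$ on the $y_j$.

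The product of the weights is at least $\tau^{n-d}\eta_1^{a_{n-d}}/R_{n-d}$. This proves (1), since
$$d(n-d)+(d+1)a_{n-d}=(d+1)2^{n-d}-n-1\leq a_n.$$

Let $\tilde u_0$ be the valuation centered at the generic point of $X_z$ that is monomial in the $z_i$ with the weights of $u_0$. We claim that every anti-canonical divisor $D$ satisfies
\begin{equation}\label{fiber}
v(D)\leq\tau\,\tilde u_0(D)+C.
\end{equation}
Write $mD=\Div(g)$ for a section $g$ of the line bundle $-mK_X$. By flatness, the initial form of $g$ along $X_z$ is a sum of terms $z^\alpha g_\alpha$ with $g_\alpha\in H^0(X_z,-mK_{X_z})$ and $u_0(z^\alpha)=\tilde u_0(g)$. A nonzero $g_\alpha$ has multiplicity at most $Cm$ at $x$, by Theorem \ref{bab}. So the Taylor series of $g$ contains a monomial $z^\alpha y^\gamma$ with $|\gamma|\leq Cm$, which proves \eqref{fiber}.

\emph{Proof of (2).} Let $D$ be as in (2). Put $D_s=(1-s)B+sD$ and $\psi_s=\psi_{D_s}$. We show that some admissible valuation $u$ on $Z$ satisfies
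\begin{equation}\label{line}
\psi_s(u)\leq5\eta_1-\frac{s\eta_1}{2\tau}\qquad(0\leq s\leq1).
\end{equation}

Suppose that $D_\tau$ is not generically klt. Then there is a valuation $v'$ with $v'|_Z=0$, $A_B(v')=5\eta_1$ and $A_{D_\tau}(v')\leq0$. Hence $\psi_s(0)\leq A_{D_s}(v')\leq5\eta_1(1-s/\tau)$, and $u=0$ works.

Suppose that $D_\tau$ is generically klt. Lemma \ref{cbf} gives $\Delta$ with $\psi_\tau-\psi_0/10\leq A_\Delta\leq\psi_\tau$. The assumption $A_D\leq2A_B$ implies $\psi_s\leq(1+s)\psi_0$, so $A_\Delta\leq2A_{\Delta_0}$. Also $v(D)\geq-A_D(v)\geq R_n$. By \eqref{fiber},
$$A_\Delta(u_0)\leq A_{D_\tau}(\tilde u_0)\leq n-\tau\,\tilde u_0(D)\leq n+C-R_n\leq-R_{n-d},$$
provided $R_n$ is large enough. The induction hypothesis now gives an admissible $u$ with $A_{\Delta_0}(u)\leq\eta_1$ and $A_\Delta(u)\leq-\eta_1$. Therefore
$$0\leq\psi_0(u)\leq2\eta_1,\qquad\psi_\tau(u)\leq-\eta_1/2.$$
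For $s\leq\tau$ we have $\psi_s(u)\leq2\psi_0(u)\leq4\eta_1$. For $s\geq\tau$, concavity gives $\psi_s(u)\leq(s/\tau)\psi_\tau(u)$. This proves \eqref{line}.

By \eqref{line}, Proposition \ref{lift} applies to $B$ and $D$ with
$$c_1=5\eta_1=\frac\eta{2Q},\qquad c_2=5\eta_1-\frac{\eta_1}{2\tau}\leq-\frac{3\eta}2.$$
It gives $1\leq q\leq Q$ and an admissible $w$ with $A_B(w)\leq qc_1+\eta/2\leq\eta$ and $A_D(w)\leq qc_2+\eta/2\leq-\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Every field has a regular extension that is pseudo algebraically closed \cite[Chapter 13]{FJ}. The divisors over $X_{\bar k}$ of log discrepancy less than one form a finite set. A regular extension changes neither this set nor its Galois orbits, so it preserves $\delta_\epsilon$. We may therefore assume that $k$ is pseudo algebraically closed.

Let $v$ be given by Proposition \ref{mono} for $B+M$ and $\eta=\epsilon/3$. Choose a rational number $\sigma$ with
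$$\frac{\delta_\epsilon}{4(n+1)}\leq\sigma\leq\frac{\delta_\epsilon}{2(n+1)},$$
and put $\rho=(R_n+n)/\sigma$. We claim that $v(G)<\rho$ for every effective $G\sim_\bQ L$.

Otherwise put $D=B+(1-\sigma)M+\sigma G$. By \eqref{half} we have $A_D\leq A\leq2A_{B+M}$, and also $A_D(v)\leq n-\sigma\rho=-R_n$. So there is an admissible $w$ with
$$A(w)\leq2\eta<\epsilon,\qquad A(w)/2-\sigma w(G)\leq A_D(w)<0.$$
Thus $w$ is a positive integer multiple of $\ord_E$, with $E$ geometrically integral and $A(E)<\epsilon$. By \eqref{ST},
$$S(E)\geq\frac{\ord_E(G)}{n+1}>\frac{A(E)}{2\sigma(n+1)}\geq\frac{A(E)}{\delta_\epsilon},$$
contrary to the definition of $\delta_\epsilon$. The claim follows.

For divisible $m$, a section of $mL$ is therefore determined by its Taylor coefficients of weight less than $m\rho$. Counting monomials gives
$$\Vol(L)\leq\rho^nR_n\eta^{-a_n}\leq C\,\delta_\epsilon^{-n}\epsilon^{-a_n}.\qedhere$$
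\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (1), Theorem \ref{main}(1) forces $\delta_\epsilon<1$, which is the first assertion.

Now let $k=\bC$. The linear algebraic group $\Aut(X,B)$ has a finite subgroup $\mathsf G$ meeting every component. The identity component fixes each of the finitely many divisors of log discrepancy less than one, so it suffices to find a $\mathsf G$-invariant $E$. Let $k'$ be the function field of a faithful representation of $\mathsf G$. Twist $(X,B)$ by the Galois extension $k'/k'^{\mathsf G}$. The geometrically integral divisors of log discrepancy less than one over the twist correspond to the $\mathsf G$-invariant ones over $X$, with the same $A$ and $S$. Apply the first assertion to the twist.

For (2), take $\epsilon=1$. The center of a geometrically integral divisor of log discrepancy less than one would be a $k$-rational singular point. Hence $\delta_1(X)=1$.

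In (3), Theorem \ref{main}(2) and \eqref{ST} bound the $\alpha$-invariant $\inf_EA(E)/T(E)$ of $X_{\bar k}$ from below. By \cite{Ji20}, klt Fano varieties of fixed dimension whose volumes and $\alpha$-invariants are bounded from below form a bounded family.
\end{proof}

\end{document}
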